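\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hb}{\mathcal{H}}
\newcommand{\id}{\operatorname{id}}

\title[Beyond pseudo-Abelian integrals]{Beyond pseudo-Abelian integrals: superpolynomial growth in the first order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a planar polynomial vector field with a period annulus. The first Melnikov function of a perturbation $X+\epsilon Y$ is an Abelian integral if $X$ is Hamiltonian and a pseudo-Abelian integral if $X$ is Darboux integrable. We study it for the other classical kind of centers, the reversible ones.

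We construct reversible fields of degree $n$ for which this function changes sign at least $\exp\big((\log n)^{3/2}/(15\sqrt{\log\log n})\big)$ times. The perturbation may be constant, and one field $X$ serves for a whole open set of perturbations. The same lower bound holds for the number of critical periods.

We also show that the first-order problem for reversible centers and constant perturbations is equivalent to Hilbert's sixteenth problem itself, up to a linear change of the degree and a polynomial factor.
\end{abstract}

\maketitle

\section{Introduction and main results}

The infinitesimal Hilbert problem asks how many limit cycles can be born from a continuous family of cycles of a planar polynomial vector field, see \cite[Problem 1989-17]{A}. Its first-order part has been treated one class of centers at a time. For Hamiltonian centers, Varchenko \cite{V} and Khovanskii \cite{Kh} proved that a bound in terms of the degree exists, and an explicit bound was given in \cite{BNY}. For Darboux centers, local bounds were obtained under genericity assumptions in \cite{BM,N}, and for unfoldings of an exponential factor in \cite{BMN}. Finiteness of the Hilbert numbers has been announced in \cite{O}. It implies a bound for all centers, but gives no rate of growth.

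This approach rests on the expectation that the first-order problem is simpler than the full one. We show that the expectation fails for reversible centers, and that for them there is no polynomial bound.

Let $X$ be a real polynomial vector field on $\R^2$. Let $U$ be a period annulus of $X$, that is, an open annulus filled by cycles. Choose an analytic first integral $H$ on $U$ without critical points, and let $\gamma(h)=\{H=h\}$. For a polynomial vector field $Y$, the displacement function of $X+\epsilon Y$ equals $\epsilon I(h)+O(\epsilon^2)$, where
\begin{equation}\label{eq:I}
I(h)=\int_{\gamma(h)}dH(Y)\,dt
\end{equation}
is the \emph{first Melnikov function} and $t$ is the time of $X$. If $H=P_1^{a_1}\cdots P_k^{a_k}e^{R/Q}$, then $\pm I(h)/h$ is the pseudo-abelian integral of \cite{BMN}. A function has \emph{at least $z$ sign changes} if it takes nonzero values of alternating signs at $z+1$ successive points. For $I$ this property does not depend on the choice of $H$.

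\begin{definition}
The field $X=A\partial_x+B\partial_y$ is \emph{reversible} if $A$ is odd and $B$ is even in $y$. We use three quantities with values in $\mathbb N\cup\{\infty\}$:
\begin{enumerate}
\item $\Hb(n)$ is the supremum of the number of limit cycles of fields of degree at most $n$;
\item $Z(n)$ is the supremum of the number of sign changes of \eqref{eq:I} over all $X,Y$ of degree at most $n$ and all period annuli of $X$;
\item $Z_0(n)$ is the same supremum for reversible $X$ and $Y=\partial_x$.
\end{enumerate}
\end{definition}

Put
\[
\Omega(n)=\exp\left(\frac{(\log n)^{3/2}}{15\sqrt{\log\log n}}\right).
\]

\begin{theorem}\label{main}
There is an absolute constant $n_0$ with the following property. Let $\mathcal Y$ be a compact set of polynomial vector fields of bounded degree whose first components are positive at the points $(1,0)$ and $(-1,0)$. Then for every $n\ge n_0$ there is a reversible field $X$ of degree at most $n$, with a period annulus on which the first Melnikov function of every $Y\in\mathcal Y$ has at least $\Omega(n)$ sign changes.
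\end{theorem}

\begin{example}
One can take $\mathcal Y=\{\partial_x\}$. One can also take a small ball around $\partial_x$ in the space of fields of a given degree. So the zeros do not come from a fine tuning of the perturbation, and even their average number over a ball of perturbations is superpolynomial.
\end{example}

The next theorem holds whether or not the Hilbert numbers are finite.

\begin{theorem}\label{equiv}
For all $n\ge1$,
\[
Z_0(n)\le Z(n)\le \Hb(n)\le 2n^2(n+1)\big(Z_0(8n+13)+4\big).
\]
\end{theorem}

Thus an explicit bound for first Melnikov functions of constant perturbations of reversible centers would be an explicit solution of Hilbert's sixteenth problem.

\begin{corollary}
$\Hb(n)\ge Z(n)\ge Z_0(n)\ge\Omega(n)$ for $n\ge n_0$.
\end{corollary}

Smale \cite{S} asked whether $\Hb(n)\le n^q$ for some constant $q$. The corollary shows that such a bound fails already for cycles detected in the first order. Earlier lower bounds for $\Hb(n)$ have order $n^2\log n$ \cite{CL}, $n^{2.221}$ \cite{LQS} and $n^4$ \cite{L}.

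The construction also applies to the period function, for which quadratic lower bounds were found in \cite{GLY}.

\begin{theorem}\label{period}
For every $n\ge n_0$ there is a reversible field of degree at most $n$ with a period annulus whose period function has at least $\Omega(n)$ isolated critical points.
\end{theorem}

\begin{remark}
We do not claim that the centers constructed here have Darboux first integrals. We neither prove nor disprove a polynomial bound for pseudo-abelian integrals. The theorems show that such a bound cannot follow from the existence of an analytic first integral alone.
\end{remark}

\section{Plan of the proof}

\subsection{A short formula with many zeros}
The first step is to write a sum of real powers with $N^m-1$ sign changes by an arithmetic formula of size $N^{O(\sqrt m)}$. The terms of the sum are indexed by labelings of a tree. At a test point one term dominates, and its labels are the $m$ digits of that point.

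To find a digit, a vertex needs all the preceding digits. If it recomputes them in its own subtree, the tree has depth $m$, and the formula is as long as the sum. We let the vertices communicate through $k=\sqrt m$ sums of labels, called loads. Each load serves $k$ different scales. A vertex then recomputes only the digits at least $k$ positions before its own, and the depth drops to $k$. This reuse of the loads is the main point of Section~\ref{sec:digits}.

Reading digits by weights of different scales comes from Carstensen's lower bound for parametric shortest paths \cite{C}, see also \cite{MS}. Formulas without subtraction cannot have so many dominating terms \cite{HY}. Subtraction enters our formula when the loads are fixed by interpolation, a device due to Ben-Or, see \cite{NW}.

\subsection{From formulas to transition maps}
In Section~\ref{sec:words} we turn the formula into a short composition of powers and translations. Sums correspond to compositions and products to commutators, as in the work of Barrington \cite{Ba} and of Ben-Or and Cleve \cite{BC}. In Section~\ref{sec:transport} we approximate the composition by a transition map of a polynomial field.

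The closest earlier work is that of Liu, Qin and Sun \cite{LQS}. They also use first variations of compositions of powers and translations, and realize them in polynomial fields. Their zeros come from iterating a fixed template, which gives a power bound. We do not use their results, and our proofs are self-contained.

\subsection{Doubling}
Arcs of trajectories joining a line to itself become closed after a fold along this line. This is the classical way to produce reversible centers, see \cite{Zo}. In Section~\ref{sec:double} we slow down the field near the fold. The Melnikov function then concentrates at the two ends of the arc, and measures the derivative of the transition map. All three theorems follow from this formula.

\section{Reading digits}\label{sec:digits}

Fix an integer $k\ge4$ and put
\[
m=k^2,\qquad N=2m^k,\qquad q=\frac1{2N}.
\]
For $\xi\in\{0,\dots,N-1\}^m$ let $s_\xi=\sum_{j=1}^m\xi_jq^j$. These $N^m$ numbers are ordered as the sequences $\xi$ are ordered lexicographically. Since $N$ is even, the parity of $\xi_m$ alternates along them.

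\subsection{The tree}
Let $T$ be the set of nonempty sequences $v=(i_1,\dots,i_d)$ in $\{1,\dots,m\}$ such that $i_{j+1}\le i_j-k$ for all $j<d$. The \emph{type} of $v$ is $i(v)=i_d$. The \emph{children} of $v$ are the sequences $(v,j)$ with $1\le j\le i(v)-k$. The \emph{top vertices} $(1),\dots,(m)$ are regarded as the children of the empty sequence $\varnothing$. A sequence in $T$ has length at most $k$, and it is determined by its set of entries. Hence $|T|\le m^k<N$.

A \emph{labeling} is a map $r:T\to\{0,\dots,N-1\}$. Its \emph{loads} are
\[
\ell_a(r)=\sum_{i(v)\equiv a}r(v)<N^2,\qquad a\in\Z/k\Z.
\]
Congruences and indices of loads are taken modulo $k$.

Let $1\le i\le m$, and suppose that $v=\varnothing$ or $i(v)\ge i+k$. Then $v$ has children of all types $j<i$, and we put
\[
\alpha_i^v(r)=\sum_{j<i}q^j\,r(v,j).
\]
For $s\in\R$ define
\begin{multline}\label{eq:Ei}
E_i(r,s)=\sum_{i(v)=i}\big(2s\,r(v)-q^i r(v)^2\big)-2\,\ell_i(r)\,\alpha_i^\varnothing(r)\\
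+2\sum_{i(v)>i,\ i(v)\equiv i}r(v)\,\alpha_i^v(r).
\end{multline}
Let $r_\xi$ be the labeling $r_\xi(v)=\xi_{i(v)}$.

\begin{lemma}\label{lem:max}
Let $E=\sum_{i=1}^m\mu^iE_i$ with $\mu>0$ small enough. Then for every $\xi$ the labeling $r_\xi$ is the unique maximizer of $E(\cdot,s_\xi)$.
\end{lemma}

\begin{proof}
Suppose that $r$ agrees with $r_\xi$ at all vertices of types less than $i$. Then all the numbers $\alpha_i^v(r)$ in \eqref{eq:Ei} are equal to $\alpha=\sum_{j<i}q^j\xi_j$. The last sum in \eqref{eq:Ei} therefore cancels the contribution to the middle term of the vertices of types greater than $i$. The vertices of types less than $i$ contribute a number $c$ that depends only on $\xi$ and $i$. We get
\[
E_i(r,s_\xi)=c+\sum_{i(v)=i}\big(2(s_\xi-\alpha)\,r(v)-q^i r(v)^2\big).
\]
Write $s_\xi-\alpha=q^i(\xi_i+\beta)$. Then $0\le\beta\le (N-1)q/(1-q)<1/2$, and
\begin{equation}\label{eq:square}
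E_i(r,s_\xi)=c+q^i\sum_{i(v)=i}\Big((\xi_i+\beta)^2-\big(r(v)-\xi_i-\beta\big)^2\Big).
\end{equation}
The right-hand side depends only on the labels of type $i$. It is maximal exactly when all of them equal $\xi_i$.

Now let $r\ne r_\xi$, and let $i$ be the least type at which the two labelings differ. Formula \eqref{eq:square} applies to each index $j\le i$. It gives $E_j(r,s_\xi)=E_j(r_\xi,s_\xi)$ for $j<i$, and $E_i(r,s_\xi)<E_i(r_\xi,s_\xi)$. Hence $E(r,s_\xi)<E(r_\xi,s_\xi)$ for small $\mu$. There are finitely many pairs $(r,\xi)$, so one $\mu$ serves for all of them.
\end{proof}

\subsection{The generating function}
Fix such a $\mu$. For $\rho>0$ put
\begin{equation}\label{eq:F}
F(\rho)=\sum_r(-1)^{r((m))}\exp\big(\Lambda E(r,\log\rho)\big).
\end{equation}
Since $E$ is affine in $s$, this is a finite linear combination of real powers of $\rho$. By Lemma~\ref{lem:max}, for large $\Lambda$ the sign of $F(e^{s_\xi})$ is $(-1)^{\xi_m}$ for all $\xi$. We fix such a $\Lambda$. Then \emph{$F$ has at least $N^m-1$ sign changes.}

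We now write $F$ by a short formula. Each term of \eqref{eq:Ei} is of one of three kinds: a function of $s$ and of one label, a multiple of the product of a label and the label of the parent, or a multiple of the product of a top label and a load. Therefore
\[
E(r,s)=\sum_{v\in T}e_v\big(r(v),p_v,s\big),
\]
where each $e_v$ is affine in $s$. Here $p_v$ is the vector $\ell(r)$ of loads if $v$ is a top vertex, and the label of the parent of $v$ otherwise.

Introduce variables $\zeta_a$, $a\in\Z/k\Z$. Starting from the leaves, define
\begin{equation}\label{eq:C}
C_v(p)=\sum_{u=0}^{N-1}\pm\,\zeta_{i(v)}^{\,u}\exp\big(\Lambda e_v(u,p,\log\rho)\big)\prod_{w\text{ child of }v}C_w(u).
\end{equation}
The sign is $(-1)^u$ for $v=(m)$, and $+$ for all other vertices.

\begin{lemma}\label{lem:formula}
The function $F$ is a real linear combination of at most $N^{4k}$ products $C_{(1)}(\ell)\cdots C_{(m)}(\ell)$, in each of which $\ell$ and $\zeta$ are given fixed real values.
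\end{lemma}

\begin{proof}
Fix $\ell\in\{0,\dots,N^2-1\}^k$ and expand the product. It is a sum over all labelings, and the term of $r$ contains the monomial $\zeta^{\ell(r)}$. Hence the coefficient of $\zeta^\ell$ is the part of \eqref{eq:F} with $\ell(r)=\ell$.

The product has degree less than $N^2$ in each $\zeta_a$. By Lagrange interpolation, this coefficient is a linear combination, with constant coefficients, of the values of the product at the $N^{2k}$ points of $\{1,\dots,N^2\}^k$. It remains to sum over the $N^{2k}$ values of $\ell$.
\end{proof}

\section{Words and commutators}\label{sec:words}

For $\nu>0$ let
\[
G_{\nu,t}(\rho)=(\rho^\nu+\nu t)^{1/\nu}.
\]
This is the time-$t$ flow of $\rho^{1-\nu}\partial_\rho$. A \emph{word of length $K$} is a composition of $K$ such maps. Its inverse is a word of the same length. In this section $f$ and $g$ denote finite linear combinations of real powers of $\rho$, and limits are taken with all derivatives, uniformly on compact subsets of $(0,\infty)$.

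\begin{definition}
The function $f$ is \emph{$K$-realizable} if there are words $W_\epsilon$ of length at most $K$, with exponents $\nu$ independent of $\epsilon$ and times tending to zero, such that
\[
W_\epsilon(\rho)=\rho+\epsilon\,\rho f(\rho)+o(\epsilon),\qquad\epsilon\to+0.
\]
The \emph{cost} $\|f\|$ is the least $K$ such that $\rho^{-\nu}f$ is $K$-realizable for all sufficiently large $\nu$.
\end{definition}

\begin{lemma}\label{lem:cost}
For all real $c$ and $\lambda$,
\begin{gather*}
\|c\rho^\lambda\|\le1,\qquad \|c\rho^\lambda f\|\le\|f\|,\\
\|f+g\|\le\|f\|+\|g\|,\qquad \|fg\|\le4\big(\|f\|+\|g\|\big).
\end{gather*}
\end{lemma}

\begin{proof}
The word $G_{\nu,c\epsilon}$ realizes $c\rho^{-\nu}$. Rescaling $\epsilon$ multiplies the realized function by a positive constant, and inverting the word changes its sign. Composing two words adds the realized functions. This proves the first three inequalities.

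Put $\{f,g\}=\rho(fg'-f'g)$. Suppose that $A_\epsilon$ and $B_\epsilon$, of lengths $K$ and $K'$, realize $f$ and $g$. Write $A=A_{\sqrt\epsilon}=\id+a$ and $B=B_{\sqrt\epsilon}=\id+b$. Then
\[
B\circ A-A\circ B=(b\circ A-b)-(a\circ B-a)=\epsilon\,\rho\{f,g\}+o(\epsilon).
\]
Since $(A\circ B)^{-1}\to\id$, the word
\[
B\circ A\circ(A\circ B)^{-1}=\id+(B\circ A-A\circ B)\circ(A\circ B)^{-1}
\]
realizes $\{f,g\}$. Its length is $2(K+K')$. The last inequality now follows from the identity
\[
2\rho^{-\nu}fg=\{\rho^{-\nu/2-1}f,\ \rho^{-\nu/2+1}g\}-\{\rho^{-\nu/2}f,\ \rho^{-\nu/2}g\}.\qedhere
\]
\end{proof}

A \emph{link} is a power map $\rho\mapsto\rho^\nu$ with $\nu>0$, or an increasing affine map. A \emph{chain} is a composition of links. It is \emph{defined on} an interval $J$ if $J$ and all its successive images lie in $(0,\infty)$. Each $G_{\nu,t}$ is a chain of three links.

\begin{proposition}\label{prop:word}
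There are a chain $W$ with at most $3N^{6k}$ links, defined on a compact interval $J$, and interior points $\rho_1<\dots<\rho_{N^m}$ of $J$ at which $W(\rho)-\rho$ takes nonzero values of alternating signs.
\end{proposition}

\begin{proof}
Arrange a product of at most $m$ factors in a binary tree of depth $\lceil\log_2m\rceil$. By Lemma~\ref{lem:cost}, its cost is at most $4m^2$ times the sum of the costs of the factors. Hence it is at most $4m^3$ times the largest of these costs. Note that $4m^3\le N$.

Fix real values of $\zeta$ and $p$ in \eqref{eq:C}. If $v$ is a leaf, then $\|C_v(p)\|\le N$. By induction, $\|C_v(p)\|\le N^{2d-1}$ if the subtree of $v$ has at most $d$ levels. As $d\le k$, each product in Lemma~\ref{lem:formula} has cost at most $N^{2k}$. Therefore $\|F\|\le N^{6k}$.

Let $W_\epsilon$ realize $\rho^{-\nu}F$. Let $\rho_j$ be the points $e^{s_\xi}$, and let $J\subset(0,\infty)$ contain them in its interior. For small $\epsilon$ the chain $W=W_\epsilon$ is defined on $J$, and $W(\rho_j)-\rho_j$ has the sign of $F(\rho_j)$.
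\end{proof}

\section{Transport along a polynomial field}\label{sec:transport}

\begin{definition}\label{def:arch}
Let $V=A\partial_x+B\partial_y$ be a polynomial field, and let $J\subset(0,\infty)$ be an interval. We say that $V$ has a \emph{family of arches} over $J$ if
\begin{enumerate}
\item the polynomial $b(x)=B(x,0)$ is odd, and positive for $x>0$;
\item for each $p\in J$ the trajectory starting at $(p,0)$ stays in $\{y>0\}$ until it reaches a point $(-S(p),0)$ with $S(p)>0$.
\end{enumerate}
We call $b$ the \emph{speed} and $S$ the \emph{transition} of the family. By transversality $S$ is analytic, and $S'>0$.
\end{definition}

\begin{proposition}\label{prop:host}
Let $S_*$ be a chain with $l$ links defined on a compact interval $J$. Then there are polynomial fields of degree at most $12l+25$ with families of arches over $J$ whose transitions are arbitrarily close to $S_*$ in $C^1(J)$. All of them have the same speed, which depends only on the number of links and on the exponents of the power links.
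\end{proposition}

\begin{proof}
We work in the variable $\rho=x^2+y^2$ with the chain $\rho\mapsto S_*(\sqrt\rho)^2$. It has $l+2$ links.

\emph{Step 1: rational flows.} An affine link is a dilation followed by a translation. These are flows of $\rho\partial_\rho$ and $\partial_\rho$, and the trajectories involved stay in $(0,\infty)$.

For a power link consider the Darboux function $g(\rho)=\rho(1+\rho)^{1/\nu-1}$. Its logarithmic derivative
\[
\frac{\rho g'}{g}=\frac{1+\rho/\nu}{1+\rho}
\]
is positive, and tends to $1$ at zero and to $1/\nu$ at infinity. Also $g\sim\rho$ at zero and $g\sim\rho^{1/\nu}$ at infinity. Therefore
\[
\sigma^\nu g^{-1}\big(\sigma^{-2}g(\sigma\rho)\big)\longrightarrow\rho^\nu\qquad(\sigma\to+0)
\]
in $C^1$ on compact subsets of $(0,\infty)$. The left-hand side is a composition of two dilations and a flow of the field
\[
\frac{g}{g'}\,\partial_\rho=\frac{\rho(1+\rho)}{1+\rho/\nu}\,\partial_\rho.
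\]

So our chain is $C^1$-approximated by compositions of $L\le3l+6$ flows, of fields $w_j(\rho)\partial_\rho$ over times $t_j$. Only the times depend on the accuracy. Let $d_j(\rho)$ be the denominator of $w_j$, so that $d_j=1$ or $d_j=1+\rho/\nu$.

\emph{Step 2: one equation.} Choose $0<\theta_1<\dots<\theta_L<\pi$ and consider
\begin{equation}\label{eq:ode}
\frac{d\rho}{d\theta}=\sum_{j=1}^L t_j\,\beta_j(\theta)\,w_j(\rho),\qquad
\beta_j(\theta)=\frac{\tau}{\pi\big(\sin^2(\theta-\theta_j)+\tau^2\big)}.
\end{equation}
Cut $[0,\pi]$ into $L$ intervals, the $j$-th of which contains $\theta_j$ in its interior. As $\tau\to+0$, the integral of $\beta_j$ over the $j$-th interval tends to $1$, and the integrals of the other $\beta_i$ over it tend to $0$. If only the $j$-th term is kept, the solution operator across this interval is the flow of $w_j\partial_\rho$ over the time $t_j\int\beta_j$.

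Apply Gronwall's inequality to \eqref{eq:ode} and to its variational equation. It shows that the solutions in question exist on $[0,\pi]$ for small $\tau$. It also shows that the map from $\theta=0$ to $\theta=\pi$ converges in $C^1$ to the composition of the $L$ flows.

\emph{Step 3: the planar field.} Let $\theta$ be the polar angle, and put
\[
Q_j=(y\cos\theta_j-x\sin\theta_j)^2+\tau^2\rho=\rho\big(\sin^2(\theta-\theta_j)+\tau^2\big).
\]
The trajectories of the rational field
\[
(-y\partial_x+x\partial_y)+\frac{\tau}{2\pi}\sum_{j=1}^L\frac{t_jw_j(\rho)}{Q_j}\,(x\partial_x+y\partial_y)
\]
satisfy $\dot\theta=1$ and \eqref{eq:ode}. Multiply it by $\prod_jQ_jd_j$, which is positive outside the origin. In each fraction $w_j/Q_j$ the degree of the numerator does not exceed that of the denominator. So the result is a polynomial field of degree at most $4L+1\le12l+25$.

Up to a positive constant, by which we divide the field, its second component on the axis is $x^{2L+1}\prod_jd_j(x^2)$. This polynomial is odd, positive for $x>0$, and independent of $\tau$ and of the times $t_j$. The half-turns of the trajectories are the required arches.
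\end{proof}

\section{Doubling a family of arches}\label{sec:double}

Let $V=A\partial_x+B\partial_y$, of degree at most $d$, have a family of arches over an open interval $J$, with speed $b$ and transition $S$. For $\delta>0$ put
\[
X^*=2yA(x,y^2)\,\partial_x+B(x,y^2)\,\partial_y,\qquad X_\delta=(y^2+\delta^2)X^*.
\]
The field $X_\delta$ is reversible and has degree at most $2d+3$.

The fold $(x,y)\mapsto(x,y^2)$ sends $X^*$ to $2yV$. On the axis $X^*=b(x)\partial_y$. Hence the preimage of the arch starting at $(p,0)$ is a cycle $\gamma(p)$ of $X^*$ and of $X_\delta$. It meets the axis transversally at $(p,0)$ and $(-S(p),0)$, and nowhere else. These cycles fill a period annulus. The function $H$ equal to $p$ on $\gamma(p)$ is an analytic first integral without critical points, and it is even in $y$.

\begin{proposition}\label{prop:limit}
Let $t$ be the time of $X_\delta$, and let $f$ be a continuous function on $\gamma(p)$. Then
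\begin{equation}\label{eq:mass}
\lim_{\delta\to0}\frac\delta\pi\int_{\gamma(p)}f\,dt=\frac{f(p,0)}{b(p)}+\frac{f(-S(p),0)}{b(S(p))}.
\end{equation}
In particular, the first Melnikov function $I_\delta$ of $X_\delta+\epsilon Y$, where $Y=Y_1\partial_x+Y_2\partial_y$, satisfies
\begin{equation}\label{eq:limit}
\lim_{\delta\to0}\frac\delta\pi I_\delta(p)=\frac{Y_1(p,0)}{b(p)}-\frac{Y_1(-S(p),0)}{b(S(p))\,S'(p)}.
\end{equation}
For fixed $p$, the convergence is uniform on compact sets of polynomial fields $Y$ of bounded degree.
\end{proposition}

\begin{proof}
The part of the cycle away from the axis contributes $O(\delta)$ to the left-hand side of \eqref{eq:mass}. Near a crossing take $y$ as the parameter. The contribution of the crossing is
\[
\int\frac{f}{|B(x,y^2)|}\,\frac{\delta\,dy}{\pi(y^2+\delta^2)},
\]
and it tends to the value of $f/|b|$ at the crossing. Since $b$ is odd, we get \eqref{eq:mass}.

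Now take $f=dH(Y)$. On the axis $\partial_yH=0$. Differentiating $H(p,0)=p$ and $H(-S(p),0)=p$, we find that $\partial_xH$ equals $1$ at the first crossing and $-1/S'(p)$ at the second. This gives \eqref{eq:limit}. The convergence is uniform because both sides are linear in $Y$, which ranges in a finite-dimensional space.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{period}}

Given a large $n$, let $k$ be the largest integer such that
\[
72N^{6k}+149\le n,\qquad N=2k^{2k}.
\]
As $n\to\infty$ we have $\log n\sim12k^2\log k$ and $\log\log n\sim2\log k$. On the other hand, $\log N^m\sim2k^3\log k$. Therefore
\[
\log N^m\sim\frac{(\log n)^{3/2}}{6\sqrt6\,\sqrt{\log\log n}}.
\]
Since $6\sqrt6<15$, there is an absolute constant $n_0$ such that $k\ge4$ and $N^m-2\ge\Omega(n)$ for $n\ge n_0$. Let $W$ and $\rho_j$ be given by Proposition~\ref{prop:word}.

\begin{proof}[Proof of Theorem \ref{main}]
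By compactness there is $\kappa>1$ such that
\begin{equation}\label{eq:kappa}
1/\kappa<Y_1(x,0)<\kappa
\end{equation}
for all $Y\in\mathcal Y$ and all $x$ in a fixed neighborhood of $\{1,-1\}$.

We first amplify the oscillation of $W$. Put $S_0(u)=W(u^{1/\lambda})^\lambda$ and $u_j=\rho_j^\lambda$. Then
\[
S_0'(u_j)=\big(W(\rho_j)/\rho_j\big)^{\lambda-1}W'(\rho_j).
\]
Fix $\lambda$ so large that these numbers are alternately greater than $4\kappa^2$ and less than $1/(4\kappa^2)$.

Next we shrink the range. Put
\[
\phi(u)=1+\eta u,\qquad S_*=\phi\circ S_0\circ\phi^{-1},\qquad p_j=\phi(u_j),
\]
with $\eta>0$. The chain $S_*$ has $l\le3N^{6k}+4$ links and is defined on a compact interval containing all the $p_j$ in its interior. Moreover $S_*'(p_j)=S_0'(u_j)$.

The speed $b$ provided by Proposition~\ref{prop:host} does not depend on $\eta$. As $\eta\to0$, the points $p_j$ and $S_*(p_j)$ tend to $1$. Fix $\eta$ so small that the points $p_j$ and $-S_*(p_j)$ lie in the interior of the neighborhood where \eqref{eq:kappa} holds, and
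\[
\frac12<\frac{b(p_j)}{b(S_*(p_j))}<2.
\]
All these conditions are open. By Proposition~\ref{prop:host} they hold for the transition $S$ of a family of arches of some field of degree at most $12l+25$.

Multiply the right-hand side of \eqref{eq:limit} at $p=p_j$ by $b(p_j)$. Its first term then lies between $1/\kappa$ and $\kappa$. The subtracted term is less than $1/(2\kappa)$ if $S'(p_j)>4\kappa^2$, and greater than $2\kappa$ if $S'(p_j)<1/(4\kappa^2)$. So the limits \eqref{eq:limit} alternate in sign and are bounded away from zero, uniformly in $Y\in\mathcal Y$.

For small $\delta$ the first Melnikov function of $X_\delta+\epsilon Y$ therefore has at least $N^m-1$ sign changes for every $Y\in\mathcal Y$. Finally,
\[
\deg X_\delta\le24l+53\le72N^{6k}+149\le n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{period}]
This time take $S_*=\phi\circ W\circ\phi^{-1}$ and $p_j=\phi(\rho_j)$, with $\phi(u)=1+\eta u$ as before. The chain $S_*$ has $l\le3N^{6k}+2$ links, and the speed $b$ is again independent of $\eta$.

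Choose a positive polynomial $w(x)$ of degree at most $6$ such that the function $a=1/(w|b|)$ satisfies $a(\pm1)=a'(\pm1)=1$. These conditions prescribe positive values of $w$, and some values of $w'$, at $\pm1$. They are met by $w=c(x)^2+(x^2-1)^2$ for a suitable polynomial $c$ of degree at most $3$. By Taylor's formula,
\[
a(p_j)+a(-S_*(p_j))=2+\eta\big(\rho_j-W(\rho_j)\big)+O(\eta^2).
\]
Fix $\eta$ so small that these numbers are alternately greater and less than $2$. By Proposition~\ref{prop:host} the same holds with $S_*$ replaced by the transition $S$ of a family of arches.

Let $\mathcal T(p)$ be the period of $\gamma(p)$ for the reversible field $wX_\delta$. The degree of this field is at most $24l+59\le n$. By \eqref{eq:mass} with $f=1/w$,
\[
\frac\delta\pi\,\mathcal T(p_j)\longrightarrow a(p_j)+a(-S(p_j)).
\]
For small $\delta$ the analytic function $\mathcal T-2\pi/\delta$ has at least $N^m-1$ sign changes. Hence $\mathcal T$ has at least $N^m-2$ isolated critical points.
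\end{proof}

\section{Proof of Theorem \ref{equiv}}

The inequality $Z_0(n)\le Z(n)$ is clear. If $I$ has $z$ sign changes, then so does the displacement function of $X+\epsilon Y$ for small $\epsilon>0$. Being analytic, it has $z$ isolated zeros, which correspond to distinct limit cycles. This proves $Z(n)\le\Hb(n)$.

For the last inequality, we find a transversal crossed by many limit cycles and open it into a family of arches.

\subsection{Choice of a transversal}

\begin{lemma}\label{lem:nest}
Suppose that a field of degree at most $n$ has $M$ limit cycles. Then there is an integer $K\ge(M/(2n^2)-n)/(n+1)$ with the following property. If $K\ge3$, then there is a field $A\partial_x+B\partial_y$ of degree at most $n$ such that
\begin{enumerate}
\item $B>0$ on the segment $\Sigma=[-1,1]\times\{0\}$;
\item the map $P$ of first return to $\Sigma$ is defined and analytic on $(-1,1)$, takes values in $(-1,1)$, and has at least $K-2$ isolated fixed points.
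\end{enumerate}
\end{lemma}

\begin{proof}
Divide the field by the greatest common divisor of its components. This keeps the limit cycles and leaves at most $n^2$ singular points. Each cycle surrounds a nonempty set of them. Any two such sets are nested or disjoint, so at most $2n^2$ different sets occur. Hence some $M'\ge M/(2n^2)$ cycles surround the same set. These cycles are nested, and there are no singular points between them.

Take a line through a singular point that they surround. It meets all $M'$ cycles, so it is not invariant. The normal component of the field therefore vanishes at no more than $n$ of its points. These points lie on at most $n$ of the cycles, and cut the line into at most $n+1$ open transversal intervals. One of the intervals meets $K\ge(M'-n)/(n+1)$ of the cycles. Each cycle meets it at most once, as is always the case for a transversal in the plane.

Let $\Sigma$ be the segment between the two extreme intersection points. The cycles through its endpoints bound a closed invariant annulus without singular points, and $\Sigma$ joins the two boundary components inside this annulus. Every cycle in the annulus surrounds a singular point, so it meets $\Sigma$. By the Poincar\'e--Bendixson theorem, every trajectory in the annulus is a cycle or tends to one. So every trajectory starting on $\Sigma$ returns to $\Sigma$.

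An interior point of $\Sigma$ returns to an interior point, transversally. The return map is therefore analytic on the interior of $\Sigma$. The $K-2$ remaining cycles give isolated fixed points. An affine change of coordinates brings $\Sigma$ to the required position.
\end{proof}

\subsection{Opening the transversal}
Keep the notation of Lemma~\ref{lem:nest}, with $K\ge3$. Write the field as a complex-valued function $\mathcal V=A+iB$ of the point $z=x+iy$. The map
\[
z=\psi(\zeta)=\frac{\zeta^2-1}{\zeta^2+1}
\]
sends the upper half-plane conformally onto the complement of $\Sigma$ in the Riemann sphere. The positive half-axis goes to the upper side of $\Sigma$, and the negative half-axis to the lower side. Consider the field
\[
\dot\zeta=\bar\zeta\,(\zeta^2+1)^2\,|\zeta^2+1|^{2n}\,\mathcal V(\psi(\zeta)).
\]
The real and imaginary parts of $\psi$ are quotients of real polynomials of degree at most $4$ by $|\zeta^2+1|^2$. So this field is polynomial, of degree at most $4n+5$. Since $\psi'(\zeta)=4\zeta/(\zeta^2+1)^2$, the map $\psi$ sends it to a positive multiple of $\mathcal V$ away from $\zeta=0,\pm i$.

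On the real axis its second component is
\[
b(p)=p\,(p^2+1)^{2n+2}B(\psi(p),0),
\]
which is odd and positive for $p>0$. The arcs from $\Sigma$ to its first return therefore lift to a family of arches over $(0,\infty)$. The transition is $S=\psi^{-1}\circ P\circ\psi$, where $\psi$ is restricted to $(0,\infty)$. It has at least $K-2$ isolated fixed points.

\subsection{End of the proof: Rolle's theorem}
Apply Proposition~\ref{prop:limit} with $Y=\partial_x$. Let $\Phi$ be a primitive of $b$. Then
\[
\lim_{\delta\to0}\frac\delta\pi I_\delta(p)=\frac1{b(p)}-\frac1{b(S(p))S'(p)}
=\frac{(\Phi\circ S-\Phi)'(p)}{b(p)\,b(S(p))\,S'(p)}.
\]
The denominator is positive. Since $\Phi$ is strictly increasing on $(0,\infty)$, the analytic function $\Phi\circ S-\Phi$ vanishes exactly at the fixed points of $S$. Its derivative therefore has at least $K-3$ sign changes, and so does $I_\delta$ for small $\delta$.

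The field $X_\delta$ is reversible of degree at most $2(4n+5)+3=8n+13$. Hence $K\le Z_0(8n+13)+3$. This inequality also holds trivially if $K<3$. By Lemma~\ref{lem:nest},
\[
M\le2n^2\big((n+1)K+n\big)\le2n^2(n+1)\big(Z_0(8n+13)+4\big).
\]
Taking the supremum over $M$ proves Theorem~\ref{equiv}.\qed

\begin{thebibliography}{BMN}

\bibitem[A]{A} V.~I. Arnold, \emph{Arnold's Problems}, Springer, Berlin, 2004.

\bibitem[Ba]{Ba} D.~A. Barrington, Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$, \emph{J. Comput. System Sci.} 38 (1989), 150--164.

\bibitem[BC]{BC} M. Ben-Or, R. Cleve, Computing algebraic formulas using a constant number of registers, \emph{SIAM J. Comput.} 21 (1992), 54--58.

\bibitem[BNY]{BNY} G. Binyamini, D. Novikov, S. Yakovenko, On the number of zeros of Abelian integrals, \emph{Invent. Math.} 181 (2010), 227--289.

\bibitem[BM]{BM} M. Bobie\'nski, P. Marde\v si\'c, Pseudo-Abelian integrals along Darboux cycles, \emph{Proc. Lond. Math. Soc.} (3) 97 (2008), 669--688.

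\bibitem[BMN]{BMN} M. Bobie\'nski, P. Marde\v si\'c, D. Novikov, Pseudo-Abelian integrals: unfolding generic exponential case, \emph{J. Differential Equations} 247 (2009), 3357--3376.

\bibitem[C]{C} P. Carstensen, \emph{The complexity of some problems in parametric linear and combinatorial programming}, Ph.D. thesis, University of Michigan, 1983.

\bibitem[CL]{CL} C. Christopher, N. Lloyd, Polynomial systems: a lower bound for the Hilbert numbers, \emph{Proc. Roy. Soc. London Ser. A} 450 (1995), 219--224.

\bibitem[GLY]{GLY} A. Gasull, C. Liu, J. Yang, On the number of critical periods for planar polynomial systems of arbitrary degree, \emph{J. Differential Equations} 249 (2010), 684--692.

\bibitem[HY]{HY} P. Hrube\v s, A. Yehudayoff, Shadows of Newton polytopes, \emph{Israel J. Math.} 256 (2023), 311--343.

\bibitem[Kh]{Kh} A.~G. Khovanskii, Real analytic manifolds with the property of finiteness, and complex abelian integrals, \emph{Funktsional. Anal. i Prilozhen.} 18 (1984), no. 2, 40--50.

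\bibitem[LQS]{LQS} J. Liu, C. Qin, X. Sun, A power lower bound for the Hilbert numbers of planar polynomial vector fields, arXiv:2611.37789.

\bibitem[L]{L} E. Lundberg, A quartic lower bound for the Hilbert number, arXiv:2612.01169.

\bibitem[MS]{MS} K. Mulmuley, P. Shah, A lower bound for the shortest path problem, \emph{J. Comput. System Sci.} 63 (2001), 253--267.

\bibitem[NW]{NW} N. Nisan, A. Wigderson, Lower bounds on arithmetic circuits via partial derivatives, \emph{Comput. Complexity} 6 (1996/97), 217--234.

\bibitem[N]{N} D. Novikov, On limit cycles appearing by polynomial perturbation of Darbouxian integrable systems, \emph{Geom. Funct. Anal.} 18 (2009), 1750--1773.

\bibitem[O]{O} OpenAI, Uniform bounds for planar polynomial limit cycles, preprint, September 2026, github.com/openai/math.

\bibitem[S]{S} S. Smale, Mathematical problems for the next century, \emph{Math. Intelligencer} 20 (1998), no. 2, 7--15.

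\bibitem[V]{V} A.~N. Varchenko, Estimation of the number of zeros of an abelian integral depending on a parameter, and limit cycles, \emph{Funktsional. Anal. i Prilozhen.} 18 (1984), no. 2, 14--25.

\bibitem[Zo]{Zo} H. \.Zo\l\k{a}dek, The classification of reversible cubic systems with center, \emph{Topol. Methods Nonlinear Anal.} 4 (1994), 79--136.

\end{thebibliography}

\end{document}
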